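\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb,amsmath,amsfonts}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\N}{\mathbb N}
\newcommand{\eps}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\vr}{\varrho}
\newcommand{\cS}{\mathcal S}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cN}{\mathcal N}
\newcommand{\cL}{\mathcal L}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\avv}[1]{\langle\!\langle #1\rangle\!\rangle}
\allowdisplaybreaks
\numberwithin{equation}{section}

\title[Finite-time mixing in the IPM equation]{Finite-time mixing and anomalous dissipation in the incompressible porous media equation}
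\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct smooth solutions of the 2D incompressible porous media (IPM) equation that send all but an arbitrarily small part of their $L^2$ norm to infinite frequency in finite time. The source term is arbitrarily small and is $C^\infty$ in space and time, including at the singular time. As an application, we obtain anomalous dissipation in the vanishing diffusivity limit, with fixed smooth initial data and sources that converge in $C^\infty$.
\end{abstract}

\maketitle

\section{Introduction}

We study the 2D incompressible porous media (IPM) equation on $\T^2=[-\pi,\pi)^2$, with diffusivity $\kappa\geq0$ and source $f$:
\begin{equation}\label{ipm}
\partial_t\rho+u\cdot\nabla\rho=\kappa\Delta\rho+f,\qquad \nabla\cdot u=0,\qquad u+\nabla p=-(0,\rho).
\end{equation}
The pressure is periodic, so that $u=U\rho:=-\mathbb P(\rho e_2)$, where $\mathbb P$ is the Leray projection. Smooth solutions are unique, and they satisfy
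\begin{equation}\label{balance}
\frac12\|\rho(t)\|_{L^2}^2+\kappa\int_0^t\|\nabla\rho\|_{L^2}^2\,dt'=\frac12\|\rho_0\|_{L^2}^2+\int_0^t\!\!\int_{\T^2}f\rho\,dx\,dt'.
\end{equation}

For $\kappa=0$ and $f=0$, local well-posedness is classical \cite{CGO}. Kiselev and Yao \cite{KY} used the decay of the potential energy to show that several classes of solutions create small scales if they exist globally. In the plane, their growth result holds in $\dot H^s$ for every $s>0$. Finite-time singularities have been found since then. C\'ordoba and Mart\'inez-Zoroa \cite{CMZ} obtained them with a source that is smooth in space, Alp\"oge, Buckmaster and Coiculescu \cite{ABC} with a source that is smooth in space and time, and Zheng \cite{Z} and Dai \cite{D} with no source. These solutions are sums of layers of rapidly decreasing amplitude that concentrate at a point. In \cite{CMZ,ABC,Z} the density belongs to every $C^\beta$, $\beta<1$, at the singular time, so the singularity leaves no trace in \eqref{balance}.

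The theory of turbulence asks for much more. Can a smooth solution carry a positive part of its conserved quantity to infinite frequency in finite time? Can the dissipation in \eqref{balance} survive the limit $\kappa\to0$? For a passive scalar both are possible, if one prescribes a rough velocity \cite{DEIJ,CCS,AV}. The examples for the forced Navier--Stokes equations in \cite{BD,CP} produce such a velocity with a force of limited regularity, which drives the small scales directly. For IPM, convex integration gives weak solutions that do not conserve the $L^2$ norm \cite{CFG,Sz,IV}, but it does not produce them from a singularity of a smooth solution or from a vanishing diffusivity limit.

We answer both questions affirmatively for IPM with smooth data and smooth sources. We do not know of an earlier example of either phenomenon in this setting.

\subsection{Finite-time mixing in IPM}

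\begin{theorem}\label{thm_mix}
Let $\kappa=0$. For any $\delta\in(0,\frac12)$ and $k\in\N$ there are a stratified state $\rho_0=\rho_0(x_2)\in C^\infty(\T^2)$, with mean zero, $\|\rho_0\|_{L^\infty}=1$ and $\|\rho_0\|_{L^2}^2=2\pi^2$, and a source
\[
f\in C^\infty(\T^2\times[0,1]),\qquad \|f\|_{C^k(\T^2\times[0,1])}\leq\delta,
\]
with the following properties. The solution of \eqref{ipm} is smooth on $\T^2\times[0,1)$, it converges weakly in $L^2$ to a limit $\rho_*$ as $t\to1$, and
\begin{equation}\label{loss}
\inf_{0\leq t<1}\|\rho(t)\|_{L^2}\geq(1-\delta)\|\rho_0\|_{L^2},\qquad \|\rho_*\|_{L^2}\leq\delta\|\rho_0\|_{L^2}.
\end{equation}
In particular, $\lim_{t\to1}\|\rho(t)\|_{H^s}=\infty$ for every $s>0$.
\end{theorem}

Thus the density is almost perfectly mixed by its own velocity at the first singular time.

\subsection{Anomalous dissipation in IPM}

\begin{theorem}\label{thm_diss}
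There is an absolute constant $c>0$ such that $\rho_0$ and $f$ in Theorem~\ref{thm_mix} can be chosen with the following additional property. For all small $\kappa>0$ there are sources $f^\kappa$, with
\[
f^\kappa\to f\quad\text{in }C^\infty(\T^2\times[0,1])\quad\text{as }\kappa\to0,
\]
such that the smooth solutions $\rho^\kappa$ of \eqref{ipm} with diffusivity $\kappa$, source $f^\kappa$ and initial data $\rho_0$ satisfy
\[
\liminf_{\kappa\to0}\ \kappa\int_0^1\|\nabla\rho^\kappa(t)\|_{L^2}^2\,dt\geq c.
\]
\end{theorem}

\begin{remark}
The constant $c$ does not depend on $\delta$, so the dissipated quantity comes from the initial data and not from the source. Both theorems extend to $\T^d$, $d\geq3$, by taking solutions independent of the extra horizontal variables. We do not remove the source, and, as in \cite{BD}, the source in Theorem~\ref{thm_diss} depends on $\kappa$.
\end{remark}

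Let us describe the mechanism. At each stage, most of the torus is filled with horizontal layers of period $2\pi/\lambda$ and of amplitude close to $1$. The density increases with height on almost the whole period. The source plants a tiny seed, which grows into thin, slightly tilted fingers. We follow the fingers deep into the nonlinear regime, until they have almost erased the old layers. They then form a new stack of layers, with period $2\pi/\lambda^{220}$ and nearly the same amplitude. The new layers are tilted, and the resulting shear would suppress the next generation of fingers. We remove the tilt with a second instability, a long wave that bends the stack into a staircase with horizontal treads. The losses in volume and amplitude are summable over the stages.

The idea of letting each layer amplify a small seed for the next one, with the residual of a high order expansion placed in the source, is due to \cite{CMZ}; see also \cite{ABC}, where the background is truncated in frequency. Asymmetric periodic profiles were used for IPM in \cite{Z}, following the approach to the Euler equation in \cite{OAI}. The thin-finger model and its one-dimensional closures go back to Wooding \cite{W} and were studied by Menon and Otto \cite{MO1,MO2}. The hodograph method is classical, and we build approximate solutions around a growing mode in the spirit of Grenier \cite{G}. The new ingredients are a finger solution that transfers almost all the variance and reproduces its own profile, the solvability of the linearization around it, and the staircase step. They allow us to run the cascade with layers of order one that fill the domain.

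\subsection{Organization of the paper}
Section~\ref{sec_prelim} sets up the multiscale expansions. Section~\ref{sec_finger} constructs the finger solutions and solves the linearized equation around them. Theorem~\ref{thm_mix} is proved in Section~\ref{sec_mix}, and Theorem~\ref{thm_diss} in Section~\ref{sec_diss}.

\section{Preliminaries on multiscale expansions}\label{sec_prelim}

\subsection{Parameters and conventions}
Fix $K\in\N$ and let $\lambda$ be large. We set
\[
\eps=(\log\log\lambda)^{-4},\quad \omega=2-\eps,\quad L=(\log\lambda)^2,\quad \alpha=\lambda^{-1/100},\quad \sigma=\tfrac1{44000},\quad \mu=\lambda^{\varsigma},
\]
where the absolute constant $\varsigma>0$ is chosen after Lemma~\ref{lem_iter}. Constants $C$ are absolute, and constants $C_n$ depend on a number $n$ of derivatives. Note that $\exp(\eps^{-C_n})=\lambda^{o(1)}$, and that $e^{-\eps L/9}$ is smaller than any power of $\lambda$. The rate in $o(1)$ may depend on $K$ and on the number of derivatives, but it is uniform in all other data.

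Our expansions are truncated at finite orders that depend only on $K$. An error is \emph{negligible} if, for any prescribed $M=M(K)$, it is $O(\lambda^{-M})$ in $C^M$ once these orders are large enough.

We write $\cF(\rho)=\partial_t\rho+U\rho\cdot\nabla\rho$. A Littlewood--Paley decomposition gives
\begin{equation}\label{logU}
\|Ug\|_{L^\infty}\leq C\log\lambda\,\|g\|_{L^\infty}+C\lambda^{-100}\|\nabla g\|_{L^\infty}.
\end{equation}

\subsection{Darcy's law for an oscillating density}\label{sec_two}
For a function of $\vt\in\T$, let $\av{g}$ be its average and $\tilde g=g-\av g$. Consider
\[
\rho(x,t)=\vr(x,t,\Lambda S(x,t)),
\]
where $S$ is defined near the support of $\tilde\vr$ and $\frac13\leq|\nabla S|\leq3$. In all our applications $\partial_\vt$ costs a factor $\mu$, while $\Lambda^{-1}\nabla_x$ applied to $\vr$ or $\nabla S$ gains a factor $\delta\mu$, for some $\delta\leq\lambda^{-1/2}$.

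Let $D=\Lambda^{-1}\nabla_x+\nabla S\,\partial_\vt$, and write $D\cdot D=\mathcal A_0+\mathcal A_1$ with $\mathcal A_0=|\nabla S|^2\partial_\vt^2$. On functions with zero average, $\mathcal A_0^{-1}\mathcal A_1$ gains $\delta\mu^C$. For a large integer $n$, set
\[
\mathsf p=-\sum_{i<n}(-\mathcal A_0^{-1}\mathcal A_1)^i\mathcal A_0^{-1}D_2\tilde\vr,\qquad v=-\tilde\vr e_2-D\mathsf p,\qquad \mathcal U=U\av\vr+v .
\]
Then $v$ has zero average, it is supported where $\tilde\vr$ is, $D\cdot v$ is negligible, and
\begin{equation}\label{vlead}
v=-\tilde\vr\,\Pi_{\nabla S}+O(\delta\mu^C),\qquad \Pi_\xi:=\frac{\xi_1}{|\xi|^2}(-\xi_2,\xi_1).
\end{equation}
Here $C$ does not depend on $n$. On $\vt=\Lambda S$, the field $v$ differs from $-\tilde\vr e_2$ by a gradient and has negligible divergence. Hence $U\rho=\mathcal U|_{\vt=\Lambda S}$ up to a negligible error.

Define
\begin{equation}\label{E12}
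\begin{split}
E_1(\vr,S)&=\partial_t\vr+\mathcal U\cdot\nabla_x\vr-\partial_\vt\vr\int_0^\vt\nabla_x\cdot v\,d\vt-\kappa\Lambda^2D\cdot D\vr,\\
E_2(\vr,S)&=\partial_tS+\mathcal U|_{\vt=0}\cdot\nabla S .
\end{split}
\end{equation}
Since $\Lambda\nabla S\cdot\partial_\vt v=-\nabla_x\cdot v+\Lambda D\cdot v$, the chain rule gives
\begin{equation}\label{realize}
\cF(\rho)-\kappa\Delta\rho=\big(E_1+\Lambda E_2\,\partial_\vt\vr\big)\big|_{\vt=\Lambda S}+\text{negligible}.
\end{equation}

\subsection{Three scales}\label{sec_three}
In each step of the construction the finest oscillation has a frequency $\lambda'$ and is described by $\vt$. Its profile and its phase also depend on an intermediate oscillation $\theta=\Lambda\Phi(x,t)$. We treat $\theta\in\T$ as an independent variable. That is, in \eqref{E12}, taken at frequency $\lambda'$, we make the replacements
\[
\nabla_x\to\Lambda\cD,\quad \cD:=\Lambda^{-1}\nabla_x+\nabla\Phi\,\partial_\theta,\qquad \partial_t\to\partial_t+\Lambda\Phi_t\partial_\theta,
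\]
and we replace $U\av\vr$ by its expansion from Section~\ref{sec_two} in the variable $\theta$. After restriction to $\theta=\Lambda\Phi$, this changes $E_1$ and $E_2$ by negligible errors. We keep $\av\cdot$ for the average in $\vt$, and write $\avv\cdot$ for the average in $(\theta,\vt)$.

A step takes place on squares of a grid with side $\ell=2\pi/\lceil\Lambda^{1/2}\rceil$, and in a rescaled time $\tau\in[-L,0]$. For a square $Q$, let $Q_1\supset Q_2$ be the concentric closed squares with sides $(1-\eps)\ell$ and $(1-2\eps)\ell$. We write $g\in\cS$ if, for all orders of derivatives,
\[
|(\ell\partial_x)^\beta\partial_\tau^i\partial_\theta^j\partial_\vt^lg|\leq\lambda^{o(1)}\mu^{|\beta|+2i+j+l}.
\]
The class $\cS$ is an algebra, and each of these derivatives maps it into $\mu^2\cS$. It is preserved by $\int_0^\vt$, by $\int_{-L}^\tau$ and, thanks to \eqref{logU}, by $U$. The last two operations also preserve $W_0\cS$, where $W_0=e^{\eps\tau/9}$.

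In the next lemma, $\cX$ and $\cY$ are linear spaces defined by bounds of this kind and by support conditions.

\begin{lemma}\label{lem_iter}
Let $Z_0\in\cX$ and $\delta_0\leq\lambda^{-\sigma}$. Suppose that a map $\cN$ and a linear map $\cL$ satisfy:
\begin{enumerate}
\item[(i)] $\cN(Z_0)\in\delta_0\mu^C\cY$;
\item[(ii)] $\cN(Z+d)-\cN(Z)-\cL d\in\delta\lambda^{-\sigma/2}\mu^C\cY$ whenever $Z-Z_0\in\lambda^{-\sigma/2}\cX$, $d\in\delta\cX$ and $\delta\leq\lambda^{-\sigma/2}$;
\item[(iii)] $\cL$ has a linear right inverse $\cL^{-1}:\cY\to\mu^C\cX$.
\end{enumerate}
If $\mu^{2C}\leq\lambda^{\sigma/4}$, then there is $Z\in Z_0+\delta_0\mu^{2C}\cX$, with $Z-Z_0$ in the range of $\cL^{-1}$, such that $\cN(Z)$ is negligible.
\end{lemma}

\begin{proof}
Set $Z_{n+1}=Z_n-\cL^{-1}\cN(Z_n)$. By induction, $\cN(Z_n)\in\delta_0\mu^C\lambda^{-n\sigma/4}\cY$ and $Z_n-Z_0\in\delta_0\mu^{2C}\cX$. Stop at a large $n$.
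\end{proof}

Each power $\mu^C$ below counts a bounded number of lost derivatives, and only finitely many such powers occur. We fix $\varsigma$ so small that $\mu^{2C}\leq\lambda^{\sigma/4}$ for all of them.

\section{Finger solutions}\label{sec_finger}

Thin fingers are governed by the following equation for $r(\vt,s,t)$, where $s$ is the height:
\begin{equation}\label{model}
r_t-\tilde r\,r_s+r_\vt\,\partial_s\!\int_0^\vt\tilde r\,d\vt=\nu r_{\vt\vt}.
\end{equation}
Direct substitution shows that $r=a(s,t)+m(s,t)\cos\vt$ solves \eqref{model} if
\begin{equation}\label{am}
a_t=mm_s,\qquad m_t=m(a_s-\nu).
\end{equation}
We consider two cases:
\[
\text{(a)}\quad\nu=0,\ \ I=[-\tfrac\pi2+2\eps,\tfrac\pi2-2\eps];\qquad\qquad\text{(b)}\quad0<\nu\leq\tfrac12,\ \ I=[-\tfrac12,\tfrac12].
\]
In both, the growth rate $\gamma(s)=\cos s-\nu$ is at least $\eps$ on $I$.

\subsection{A solution that erases the stratification}

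\begin{lemma}\label{lem_finger}
In both cases \eqref{am} has a smooth solution on $\R\times(-\infty,0]$, with $0\leq m\leq1$, and with $m=0$ and $a=\sin s$ for $s\notin I$. All derivatives of order $n\geq0$ of $m$ and of $a-\sin s$ are bounded on $I$ by
\begin{equation}\label{decay}
\min\big\{\eps^{-C_n}e^{\eps t/2},\ \exp(\eps^{-C_n})(1+|t|)^{C_n}e^{\gamma(s)t}\big\}.
\end{equation}
In case (a),
\begin{equation}\label{mixed}
m(s,0)\geq1-\sqrt\eps\qquad\text{for }|s|\leq\tfrac\pi2-12\sqrt\eps.
\end{equation}
In case (b), the derivatives of $m$ have absolute bounds, and $\int_{-1}^0\int_Im^2\,ds\,dt\geq1/C$.
\end{lemma}

\begin{proof}
It suffices to solve \eqref{am} with $\nu=0$ and with $R(s)=\sin s-\nu s$ in place of $\sin s$, and then to add $\nu s$ to $a$. Let $R(I)=[-B,B]$ and $\phi=(R^{-1})'$. In case (b) we run the argument with $\eps=\frac13$. Thus in both cases $1\leq\phi\leq1/\eps$, and the derivatives of $\phi$ are bounded by powers of $1/\eps$. In case (a), $\phi(z)=(1-z^2)^{-1/2}$ and $B=\cos2\eps$.

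\emph{The hodograph map.} Let $M$ be the measure with atoms of mass $\eps$ at $\pm B$. In case (a), add to it $(1-z^2)^{-1/2}dz$ on $[-1,-B]$. On the triangle $\{m>0,\ |a|+m<B\}$ set $a_\pm=a\pm m$, $k_z=((z-a_+)(z-a_-))^{-1/2}$, and
\begin{align*}
T&=-\int_{a_+}^B\phi(z)k_z\,dz+\int k_z\,dM(z),\\
X&=X_*-\int_{a_+}^B\phi(z)(z-a)k_z\,dz+\int(z-a)k_z\,dM(z).
\end{align*}
Here $X_*=R^{-1}(B)-M(\{B\})+M([-1,-B])$, which equals $\pi/2$ in case (a). We have
\begin{equation}\label{hodo}
X_a=mT_m,\qquad X_m=mT_a .
\end{equation}
For the pair $k_z$, $(z-a)k_z$ this is immediate. For the first integrals, substitute $z=a+m\cosh y$, so that $k_z\,dz=dy$, differentiate, and integrate by parts once.

Let $\Theta=\eps^{-1}\log(4/m)$. The same substitution bounds the first integral in $T$ by $\Theta$. On $\{T\leq0\}$ it follows that $\eps(k_B+k_{-B})\leq\Theta$, and
\begin{equation}\label{size}
m\leq4e^{\eps T},\qquad B-a_+\geq\Theta^{-C},\qquad B+a_-\geq\Theta^{-C}.
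\end{equation}
Apply $\partial_a$ and $m\partial_m$ to the first integral, in the variable $y$. This produces integrals of the same kind, and boundary terms that are polynomials in $a$, $m$ and $k_B$. So any $n$ such derivatives of $T$ are $O(\Theta^{C_n})$ on $\{T\leq0\}$. Moreover $\int_{a_+}^B((z-a)k_z-1)\,dz\leq m$, and $0\leq|z-a|k_z-1\leq m^2k_z^2$. These two inequalities give, on the same set,
\begin{equation}\label{asym}
X=R^{-1}(a)+O(m\Theta^C),\qquad mT_m=\phi(a)+O(m\Theta^C).
\end{equation}

\emph{Nondegeneracy.} Let $\mathcal J=(mT_m)^2-(mT_a)^2=-4m^2\,\partial_{a_+}T\,\partial_{a_-}T$. We claim that
\begin{equation}\label{jac}
T_m>0\quad\text{and}\quad\mathcal J\geq\Theta^{-C}\qquad\text{on }\{T\leq-t_0\},
\end{equation}
with $t_0=0$ in case (a) and $t_0$ a large absolute constant in case (b). In case (b) this follows from \eqref{size} and \eqref{asym}.

In case (a), write $T=T_1+T_2$, where $T_2$ is the contribution of $z\leq-B$. The function $T_2$ is positive and decreasing in $a_-$. Since $\partial_{a_-}k_z=k_z/(2(z-a_-))$,
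\[
\partial_{a_-}T\leq\frac{T_1}{2(B-a_-)}-\int_{a_+}^B\frac{\phi(z)k_z(B-z)}{2(z-a_-)(B-a_-)}\,dz .
\]
The first term is negative when $T\leq0$. Keeping only $z-a_+\leq m(B-a_+)/2$ in the integral, we get $-m\,\partial_{a_-}T\geq(B-a_+)^2/144$.

Next, $T$ is even in $a$. Indeed,
\[
T=-\int_{a_+}^1\phi k_z\,dz+\int_B^1\phi\,(k_z+k_{-z})\,dz+\eps(k_B+k_{-B}),
\]
and $\int_{a_+}^1\phi k_z\,dz=\int_{-1}^{a_-}\phi k_z\,dz$. The last identity is the imaginary part of Cauchy's theorem in the upper half-plane for $((z^2-1)(z-a_+)(z-a_-))^{-1/2}$. Hence also $m\,\partial_{a_+}T\geq(B+a_-)^2/144$, and \eqref{jac} follows.

\emph{Inversion.} For fixed $a$, $T\to-\infty$ as $m\to0$, and $T\to+\infty$ as $m\to B-|a|$. By \eqref{jac}, each level set $\{T=t\}$ with $t\leq-t_0$ is a graph over $|a|<B$. Along it $dX/da=\mathcal J/(mT_m)>0$, and by \eqref{asym} $X$ runs through the interior of $I$. So $(s,t)=(X,T)$ is a diffeomorphism of $\{T\leq-t_0\}$ onto $\operatorname{int}I\times(-\infty,-t_0]$, and
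\[
\partial_s=\mathcal J^{-1}(mT_m\,\partial_a-T_a\,m\partial_m),\qquad\partial_t=\mathcal J^{-1}(mT_m\,m\partial_m-m^2T_a\,\partial_a).
\]
This gives $a_t=mm_s$ and $m_t=ma_s$. It also shows that derivatives of $m$ of order $n$ are $O(m\Theta^{C_n})$. As $m\to0$ at the ends of $I$, its extension by zero is smooth. By \eqref{asym}, $a-R(s)=\int_{-\infty}^tmm_s\,dt'$. Translate time by $t_0$.

The first bound in \eqref{decay} now follows from \eqref{size}. Integrating $\partial_t\log m=a_s$ then gives $m\leq\exp(\eps^{-C})e^{\gamma(s)t}$, which yields the second bound. In case (b), $T=\phi(a)\log m+O(1)$ for $|a|\leq B/2$ and $m\leq B/4$, uniformly in $\nu$. This gives the lower bound on $\iint m^2$.

\emph{The final state in case (a).} From the definitions,
\[
X-(B-a)T=\frac\pi2+\int_{a_+}^B\phi(z)(B-z)k_z\,dz+\int(z-B)k_z\,dM\geq\frac\pi2-2T_2 .
\]
If $a_->-1+\sqrt\eps$, then $k_z<2/\sqrt\eps$ for $z\leq-B$. Since $M([-1,-B])=3\eps$, we get $T_2<6\sqrt\eps$. So at $t=0$ we have $a_-\leq-1+\sqrt\eps$ for $s\leq\frac\pi2-12\sqrt\eps$. By \eqref{hodo} and \eqref{asym}, $X$ is odd in $a$. Hence $a_+\geq1-\sqrt\eps$ for $s\geq-\frac\pi2+12\sqrt\eps$, and \eqref{mixed} follows.
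\end{proof}

\subsection{Making the profile asymmetric}\label{sec_asym}
Only half of a cosine is increasing, so only half of it could be mixed at the next stage. In case (a) we repair this by relabeling $\vt$. Let $\eps'$ and $\omega'$ be the values of $\eps$ and $\omega$ at $\lambda^{220}$. Choose a smooth periodic function $j_0(y)$, with derivatives bounded by powers of $1/\eps$, such that
\[
j_0-1\text{ is odd},\qquad j_0\geq\eps',\qquad j_0=\omega'\text{ on }[-\pi+\eps',-\eps'].
\]
Let $j(y,s,t)$ be transported by the divergence-free field $(m_s\sin y,-m\cos y)$, with $j=j_0$ at $t=0$. Then $j-1$ stays odd in $y$ and $j\geq\eps'$. By \eqref{decay}, the derivatives of $j$ are bounded by $\exp(\eps^{-C_n})$, and its time derivatives decay exponentially. Define $r$ by
\begin{equation}\label{relabel}
Y(y,s,t)=\int_0^yj\,dy,\qquad r(Y(y,s,t),s,t)=a+m\cos y .
\end{equation}

The function $r$ solves \eqref{model}. Indeed, $\av r=a$ because $j-1$ is odd. The flow preserves $j\,dy\,ds=d\vt\,ds$, so in the variables $(\vt,s)$ it is divergence-free. It transports $r$, its vertical component is $-\tilde r$, and its horizontal component vanishes at $\vt=0$. These facts are equivalent to \eqref{model}.

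With $Y_*=\int_0^{-\pi/2}j_0$, we have
\begin{equation}\label{final}
r(\vt,s,0)=a(s,0)+m(s,0)\sin\frac{\vt-Y_*}{\omega'}\qquad\text{for }|\vt-Y_*|\leq\omega'(\tfrac\pi2-\eps').
\end{equation}
The final profile is therefore an increasing sine on almost the whole period. In case (b) we take $j\equiv1$.

\subsection{The linearized equation}
We localize $r$ to a square $Q$ by delaying it near the boundary. Let $h\geq0$ be smooth in the interior of $Q_1$, vanish on $Q_2$, tend to $\infty$ at $\partial Q_1$, and satisfy $|(\ell\partial_x)^\beta h|\leq(\eps^{-1}(1+h))^{C_{|\beta|}}$. For a constant $g\in[\frac19,2]$, put
\[
r^h=r(\vt,s,g\tau-h(x)),\qquad s=\theta/\omega,\qquad W=e^{g\gamma(s)\tau},
\]
with $r^h=\sin s$ outside $Q_1$. Let $\cS_Q$ be the set of functions in $W\cS$ that are supported in $\{x\in Q_1,\ s\in I\}$. By \eqref{decay}, $r^h-\sin s\in\cS_Q$. Note that $W\leq W_0$ on $I$.

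\begin{lemma}\label{lem_lin}
Let $\cL_r$ be the linearization of \eqref{model} at $r^h$, with $\partial_t=g^{-1}\partial_\tau$. For $F\in\cS_Q$ there is a solution $b\in\mu^C\cS_Q$ of $\cL_rb=F$, linear in $F$, with $\av b=0$ at $\tau=-L$. In case (a) we can require in addition that $b=0$ at $\tau=0$ on the set
\begin{equation}\label{target}
x\in Q_2,\qquad|s|\leq\tfrac\pi2-12\sqrt\eps,\qquad|\vt-Y_*|\leq\omega'(\tfrac\pi2-\eps').
\end{equation}
\end{lemma}

\begin{proof}
\emph{The symmetric profile.} First let $j\equiv1$. The operator is
\[
\cL_0b=b_t+m_s\sin y\,b_y-m\cos y\,b_s-(a_s+m_s\cos y)\tilde b-m\sin y\,\partial_s\!\int_0^y\tilde b-\nu b_{yy}.
\]
We solve $\cL_0b=F$ with zero data at $\tau=-L$. Write $b=\sum b_ne^{iny}$ and $\beta_n=\sqrt{n^2-1}\,b_n$. For $n\geq2$ the equation reads
\begin{multline*}
\partial_t\beta_n-(a_s-\nu n^2)\beta_n+d_{n-1}\big((n-1)m_s-m\partial_s\big)\beta_{n-1}\\
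-d_n\big((n+1)m_s+m\partial_s\big)\beta_{n+1}=\sqrt{n^2-1}\,F_n,\qquad d_n=\frac12\sqrt{\frac{(n-1)(n+2)}{n(n+1)}}.
\end{multline*}
Since $d_1=0$, this system is closed. The adjoint of $nm_s-m\partial_s$ is $(n+1)m_s+m\partial_s$, so the terms containing $d$ form a skew-adjoint operator on $L^2_s\ell^2_n$.

Divide by $W$. The diagonal coefficient becomes $(a_s-\cos s)-\nu(n^2-1)$, and there are new terms of order zero with coefficient $g\tau\gamma'm$. For fixed $x$, let $\|\cdot\|_N$ be the sum of the $L^2_s\ell^2_n$ norms after applying at most $N$ of the operators $\ell\partial_x$, $\partial_s$ and multiplication by $n$. The commutators with these operators have total order at most $N$. Their coefficients are derivatives of $m$ and $a-\sin s$, evaluated at time $g\tau-h$, times powers of $\eps^{-1}(1+|g\tau-h|)$. By the first bound in \eqref{decay},
\[
\frac d{dt}\|\beta/W\|_N\leq\Gamma_N(t)\|\beta/W\|_N+C_N\|F/W\|_{N+1},\qquad\int\Gamma_N\,dt\leq\eps^{-C_N}.
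\]
Truncation in $n$ and Gronwall's inequality give a smooth solution, with constants $\lambda^{o(1)}$.

The remaining part $p_0+p_1\cos y+p_2\sin y$ of $b$ satisfies
\[
\partial_tp_0-(mp_1)_s=F^0,\quad\partial_tp_1-(a_s-\nu)p_1-m\partial_sp_0=F^1,\quad\partial_tp_2-(a_s-\nu)p_2-m\partial_sp_2=F^2 .
\]
Here the $F^i$ consist of the low modes of $F$ and of terms of first order in the modes already found. This system is symmetric hyperbolic. After division by $W$ the same estimate applies. The only new term is a damping $\gamma(s)$ in the first equation, whose commutators have lower order and cost powers of $L$.

Outside $Q_1\times I$ all the equations are homogeneous ODEs, so $b$ vanishes there. Sobolev embedding gives pointwise bounds, and time derivatives are read from the equation. A bounded number of derivatives has been lost, so $b\in\mu^C\cS_Q$. Note that this solution operator preserves parity in $y$.

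\emph{The relabeled profile.} Let $\nu=0$, and put $b^*=j\cdot(b\circ Y)$. Write $\{\psi,r\}=\psi_yr_s-\psi_sr_y$. The perturbation of the stream function is
\[
-\int_0^{Y}\tilde b\,d\vt=-\int_0^y\widetilde{b^*}\,dy+\av{b^*}(Y-y).
\]
Since $j$ is transported and is the Jacobian of the relabeling,
\[
j\,(\cL_rb)\circ Y=\cL_0b^*+\{\av{b^*}(Y-y),\,a+m\cos y\}.
\]
The last term is odd in $y$. So we solve $\cL_0b^*_1=j\,(F\circ Y)$, and then $\cL_0b_2^*=-\{\av{b_1^*}(Y-y),a+m\cos y\}$. The function $b_2^*$ is odd and has zero average. Hence $b^*=b_1^*+b_2^*$ gives a solution.

\emph{The condition at $\tau=0$.} Let $\zeta$ be even and periodic in $y$, vanish at $y=0$, and be such that $\zeta_y$ is transported in the same way as $j$. Replacing $j$ by $j+\delta\zeta_y$ in \eqref{relabel} gives a family of solutions of \eqref{model} with average $a$. Differentiating at $\delta=0$, we find that $\zeta m\sin y/j$ is a solution of $\cL_rb=0$ with zero average.

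At $\tau=0$ prescribe $\zeta=-\chi jb/(m\sin y)$ for $y\in(-\pi,0)$, and extend it evenly. Here $\chi(m,y)$ is a cutoff equal to $1$ for $m\geq\frac34$ and $y\in[-\pi+\eps',-\eps']$, and supported in $m\geq\frac12$ and $y\in[-\pi+\eps'/2,-\eps'/2]$. The resulting homogeneous solution lies in $\mu^C\cS_Q$, because it contains the factor $m$. By \eqref{mixed}, adding it cancels $b$ on \eqref{target}.
\end{proof}

\section{Finite-time mixing in the IPM}\label{sec_mix}

We work on the time interval $[-1,0]$, with the singularity at $t=0$. The following definition describes the state after finitely many stages.

\begin{definition}\label{def_adm}
A function $\rho\in C^\infty(\T^2\times[-1,0])$ is \emph{$(\lambda,J)$-admissible}, with good set $G$ and amplitude $A_*$, if
\[
\rho(x,t)=\vr(x,t,\lambda S(x,t))\qquad\text{for }t\in[-\lambda^{-1/20},0],
\]
and the following holds on this interval. The profile $\vr(x,t,\theta)$ is smooth and $2\pi$-periodic in $\theta$. It is independent of $\theta$ for $x$ outside a compact set $\cK\supset G$. The phase $S$ is smooth, modulo $2\pi/\lambda$, on the $\lambda^{-1/20}$-neighborhood of $\cK$. Moreover:
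\begin{enumerate}
\item[(A1)] $|\vr|\leq\log\lambda$ and $\frac12\leq|\nabla S|\leq2$. For $1\leq i+l\leq J$, the derivatives of $\vr$ and $S$ of order $i$ in $(x,t)$ and $l$ in $\theta$ are bounded by $\lambda^{i/20}\mu^{l/2}$.
\item[(A2)] $|S_t+U\bar\vr\cdot\nabla S|\leq\lambda^{-1/2}$, where $\bar\vr$ is the average of $\vr$ in $\theta$.
\item[(A3)] For $x\in G$ and $t=0$ we have $|\partial_1S|\leq\lambda^{-1/2}$ and $\partial_2S>0$, and there are numbers $c(x)$ and $A(x)\in[A_*,1]$ with
\[
|\vr(x,0,\theta)-c(x)-A(x)\sin(\theta/\omega)|\leq\lambda^{-\sigma}\qquad\text{for }|\theta|\leq\omega(\tfrac\pi2-\eps).
\]
\end{enumerate}
\end{definition}

\begin{proposition}\label{prop_step}
For each $K$ there are $J(K)$, nondecreasing in $K$, and $\lambda_*(K)$ with the following property. Let $\lambda\geq\lambda_*(K)$ and $\lambda'=\lambda^{220}$. Let $\rho$ be $(\lambda,J(K))$-admissible, with good set $G$ and amplitude $A_*\geq\frac12$. Then there is a $(\lambda',J(K+1))$-admissible function $\rho'$, equal to $\rho$ for $t\leq-2\lambda^{-1/10}$, such that
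\begin{gather*}
|G'|\geq(1-C\sqrt\eps)|G|,\qquad A_*'=(1-\sqrt\eps)A_*,\\
\|\cF(\rho')-\cF(\rho)\|_{C^K}\leq\lambda^{-1},\qquad\|\rho'-\rho\|_{C^n}\leq(\lambda')^{2n+1}\quad\text{for }n\leq K .
\end{gather*}
\end{proposition}

Let us first deduce the main theorem.

\begin{proof}[\textbf{\textup{Proof of Theorem~\ref{thm_mix}}}]
Take a large integer $\lambda_0$ and let $\lambda_{n+1}=\lambda_n^{220}$. The corresponding values $\eps_n$ satisfy
\[
\sum_n\sqrt{\eps_n}=\sum_n(\log\log\lambda_0+n\log220)^{-2}\to0\qquad\text{as }\lambda_0\to\infty .
\]
Take $j_0$ as in Section~\ref{sec_asym}, with $\eps_0$ in place of $\eps'$. Define $\vr_0$ by $\vr_0(\int_{-\pi/2}^yj_0)=\cos y$, and set $\rho_0=\vr_0(\lambda_0x_2)$. Since $j_0-1$ is odd, $\rho_0$ has mean zero and $\|\rho_0\|_{L^2}^2=2\pi^2$. As a time-independent function, $\rho_0$ satisfies $\cF(\rho_0)=0$. For large $\lambda_0$ it is $(\lambda_0,J(k))$-admissible, with $S=x_2$, $G=\T^2$ and amplitude $1$.

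Let $K_0=k$. Put $K_{n+1}=K_n+1$ if $\lambda_{n+1}\geq\lambda_*(K_n+1)$, and $K_{n+1}=K_n$ otherwise. Then $K_n\to\infty$. Proposition~\ref{prop_step} gives $(\lambda_n,J(K_n))$-admissible functions $\rho_n$. If $\lambda_0$ is large, their amplitudes $A_n$ are as close to $1$ as we wish, and their good sets $G_n$ have measure as close to $4\pi^2$ as we wish, uniformly in $n$.

The sources $f_n=\cF(\rho_n)$ converge in $C^\infty(\T^2\times[-1,0])$ to a limit $f$, and $\|f_n\|_{C^k}\leq2/\lambda_0$. On each compact subinterval of $[-1,0)$ the sequence $\rho_n$ is eventually constant. Its limit $\rho$ is thus a smooth solution on $[-1,0)$, with source $f$ and initial data $\rho_0$. The transport equation gives
\[
\|\rho_n\|_{L^\infty}\leq2,\qquad\big|\|\rho_n(t)\|_{L^2}-\|\rho_0\|_{L^2}\big|\leq C/\lambda_0 .
\]
This proves the first part of \eqref{loss}. It also shows that $\partial_t\rho_n$ is bounded in $H^{-1}$, uniformly in $n$ and $t$. Hence $\rho(t)$ as $t\to0$, and $\rho_n(0)$ as $n\to\infty$, have the same weak limit $\rho_*$ in $L^2$.

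By (A1), one integration by parts in the direction of $\nabla S_n$ shows that, at $t=0$,
\[
\rho_n-\bar\vr_n\rightharpoonup0,\qquad\|\rho_n\|_{L^2}^2=\|\bar\vr_n\|_{L^2}^2+\int_{\T^2}\frac1{2\pi}\int_\T(\vr_n-\bar\vr_n)^2\,d\theta\,dx+o(1).
\]
By (A3), the inner average is at least $A_n^2/2-o(1)$ on $G_n$. Therefore
\[
\|\rho_*\|_{L^2}^2\leq\liminf_n\|\bar\vr_n(0)\|_{L^2}^2\leq2\pi^2+C/\lambda_0-\tfrac12\inf_nA_n^2|G_n| .
\]
The right side tends to zero as $\lambda_0\to\infty$, which proves \eqref{loss}. Finally, a bound in $H^s$, $s>0$, along a sequence of times tending to $0$ would give strong convergence in $L^2$ and contradict \eqref{loss}. We conclude by translating time by $1$.
\end{proof}

\begin{proof}[\textbf{\textup{Proof of Proposition~\ref{prop_step}}}]
Here $\kappa=0$. For use in Section~\ref{sec_diss}, we keep the diffusion term in Step 2. That step only requires $\lambda^{3/2}\leq\lambda'\leq\lambda^{220+K}$.

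\medskip
\emph{Step 1: smoothing.} Convolve $\vr$ and $S$ with a smooth compactly supported kernel of integral one, at scale $\lambda^{-1/10}$ in $(x,t)$ and at scale $\mu^{-1}$ in $\theta$. We take the kernel one-sided in time, with vanishing moments of orders $1,\dots,J$. By (A1) and Taylor's formula, derivatives of order $n\leq J$ change by $O(\lambda^{n/20}\mu^{-(J-n)/2})$. So the change is negligible for $J=J(K)$ large. This is the only condition on $J(K)$.

Using a cutoff in time, we replace $\rho$ by the smoothed two-scale function for $t\geq-\lambda^{-1/10}$, and leave it unchanged for $t\leq-2\lambda^{-1/10}$. This changes $\rho$ and $\cF(\rho)$ negligibly, and we keep the same notation. Now, for \emph{all} $i$ and $l$, the derivatives of $\vr$, $\nabla S$ and $S_t$ are bounded by $\lambda^{o(1)}\lambda^{i/10}\mu^l$. For $S_t$ we used (A2) and \eqref{logU}. The profile depends on $\theta$ only for $x$ in the closed $\frac12\lambda^{-1/20}$-neighborhood $\cK^+$ of $\cK$.

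\medskip
\emph{Step 2: fingers.} We use Section~\ref{sec_three} with $\Lambda=\lambda$, $\Phi=S$ and $\tau=\alpha^2\lambda t$, and write $\xi=\nabla S$. Consider the squares $Q$ that meet $G$. In each one choose a point of $G$, and let $q$, $u^Q$, $c$, $A$ be the values there of $\partial_2S$, $U\bar\vr$, $c(x)$, $A(x)$ at $t=0$. Applying $\ell\partial_x$ or $\partial_\tau$ to the functions from Step 1 gains at least $\lambda^{-2/5}$. So (A2) and (A3) give
\begin{equation}\label{frozen}
\begin{aligned}
S_t+U\bar\vr\cdot\xi&\in\lambda^{-2/5}\cS&&\text{on }\cK^+,\\
\xi-qe_2,\ \ U\bar\vr-u^Q&\in\lambda^{-2/5}\cS&&\text{on }Q,\\
\vr-c-A\sin(\theta/\omega)&\in\lambda^{-\sigma}\cS&&\text{on }Q\times\omega I .
\end{aligned}
\end{equation}
In the last line we also interpolated in $\theta$ between (A3) and the bounds on high derivatives.

We look for a profile $\vr+b(x,\tau,\theta,\vt)$ and, on each square, a phase
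\[
S'=\alpha(x_1-u_1^Qt)+S/q+\lambda^{-1}\Sigma(x,\tau,\theta),\qquad\eta:=\nabla S'=\alpha e_1+\xi/q+\cD\Sigma .
\]
Let $\cX$ consist of the pairs $(b,\Sigma)$ such that:
\begin{itemize}
\item $\tilde b$ vanishes outside the squares, and $\tilde b\in\cS_Q$ on each $Q$;
\item $\av b\in W_0\cS$ on $\T^2$, and $\av b$ depends on $\theta$ only for $x\in\cK^+$;
\item $\avv b\in\lambda^{-1/4}W_0\cS$, and $\Sigma\in\lambda^{-1/6}\cS$ on each $Q$.
\end{itemize}
The space $\cS_Q$ is defined with $g=qA/\omega\in[\frac19,2]$ and $\nu=\nu_0/g$, where $\nu_0=\kappa(\lambda')^2/(\alpha^2\lambda)$. We take $\cY=\cX$ and
\[
\cN_1=(\alpha^2\lambda)^{-1}\big(E_1(\vr+b,S')-E_1(\vr,S')\big),\qquad\cN_2=\alpha^{-2}E_2(\vr+b,S').
\]
Since $\vr$ is independent of $\vt$, the expression $E_1(\vr,S')$ does not involve $S'$. On $\theta=\lambda S$ it equals $\cF(\rho)-\kappa\Delta\rho$, up to a negligible error.

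Let $u_0$, $w$ and $v$ be the velocities that Section~\ref{sec_two} assigns to $\vr$, $\av b$ and $\tilde b$. Then
\begin{align*}
\alpha^2\cN_1&=\alpha^2b_\tau+S_tb_\theta+u_0\cdot\cD b+(w+v)\cdot\cD(\vr+b)-b_\vt\!\int_0^\vt\!\cD\cdot v-\kappa\lambda\Big(\cD+\frac{\lambda'}\lambda\eta\,\partial_\vt\Big)^2b,\\
\alpha^2\cN_2&=\alpha^2\Sigma_\tau-\alpha u_1^Q+S_t(q^{-1}+\Sigma_\theta)+(u_0+w+v)|_{\vt=0}\cdot\eta .
\end{align*}
Every term of $\cN_1$ has a factor linear in $b$, and every term of its oscillating part has a factor linear in $\tilde b$. Hence $\cN_1$ has the weights and supports required in $\cX$. Below, $O(\delta)$ denotes an expression that lies in $\delta\mu^C\cS$, with these weights in the case of $\cN_1$, and whose increment gains a further factor $\delta_1$ when $(b,\Sigma)$ changes by an element of $\delta_1\cX$.

We have $\cD=\xi\partial_\theta+O(\lambda^{-1/2})$. By \eqref{vlead}, up to errors $O(\lambda^{-1/2})$,
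\[
u_0=U\bar\vr-(\vr-\bar\vr)\Pi_\xi,\qquad w=U\avv b-(\av b-\avv b)\Pi_\xi,\qquad v=-\tilde b\,\Pi_\eta .
\]
Also $\Pi_\xi\cdot\xi=\Pi_\eta\cdot\eta=0$, and $\Pi_\xi=O(\lambda^{-2/5})$ on the squares. Using \eqref{frozen} and $\alpha^{-2}\lambda^{-2/5}\leq\lambda^{-1/3}$, we get
\begin{align}
\cN_1&=b_\tau+\alpha^{-2}(U\avv b\cdot\xi)(\vr+b)_\theta+\big[\Psi_\vt(\vr+b)_\theta-\Psi_\theta b_\vt\big]-\nu_0|\eta|^2b_{\vt\vt}+O(\lambda^{-1/3}),\label{N1}\\
\cN_2&=\Sigma_\tau+\alpha^{-2}U\avv b\cdot\eta+O(\lambda^{-1/3}),\label{N2}
\end{align}
where $\Psi=-\alpha^{-2}(\xi\cdot\Pi_\eta)\int_0^\vt\tilde b$. Moreover,
\[
\alpha^{-2}\xi\cdot\Pi_\eta=\frac{\eta_1(\eta_1\xi_2-\eta_2\xi_1)}{\alpha^2|\eta|^2}=q+O(\alpha^2),\qquad|\eta|^2=1+O(\alpha^2).
\]

Now compare $\cN$ with the quadratic map
\[
\cN^0(b,\Sigma)=\Big(b_\tau-q\tilde b\,\partial_\theta\big(A\sin\tfrac\theta\omega+b\big)+qb_\vt\,\partial_\theta\!\int_0^\vt\tilde b-\nu_0b_{\vt\vt},\ \ \Sigma_\tau\Big).
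\]
By \eqref{frozen} and \eqref{N1}, $\cN_1-\cN_1^0=O(\lambda^{-\sigma})$. The second, third and fourth terms of \eqref{N1} have zero average in $(\theta,\vt)$, and the same holds for their counterparts in $\cN_1^0$. So $\avv{\cN_1-\cN_1^0}=O(\lambda^{-1/3})$. By \eqref{N2}, $\cN_2-\cN_2^0=O(\lambda^{-1/5})$. Therefore $\cN-\cN^0$ takes values in $\lambda^{-\sigma}\mu^C\cY$, with the corresponding bound on increments.

Set $b_0=A(r^h-\sin s)$ on $Q\times\omega I$, and $b_0=0$ elsewhere. The first equation of \eqref{am} gives $\avv{b_0}=0$. Hence $Z_0=(b_0,0)\in\cX$, and $\cN^0(Z_0)=0$ by \eqref{model}. Let $\cL$ be the linearization of $\cN^0$ at $Z_0$. We have verified (i) and (ii) of Lemma~\ref{lem_iter}, with $\delta_0=\lambda^{-\sigma}$.

To solve $\cL(b,\Sigma)=(F_1,F_2)$, put $\Sigma=\int_{-L}^\tau F_2$ and $b=b_1+b_2$, where $b_1=\int_{-L}^\tau\av{F_1}$. On each square, $b_2$ has to solve
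\[
g\cL_rb_2=\tilde F_1+q\tilde b_0\,\partial_\theta b_1\in\mu\cS_Q,
\]
and we take it from Lemma~\ref{lem_lin}. Averaging the equation gives $\avv b=\int_{-L}^\tau\avv{F_1}$, so $(b,\Sigma)\in\mu^C\cX$. This proves (iii). In case (a), the solution $b$ is independent of $\vt$ on \eqref{target} at $\tau=0$.

Take the pair $(b,\Sigma)$ given by Lemma~\ref{lem_iter}. Multiply $b$ by a cutoff that vanishes near $\tau=-L$ and equals $1$ for $\tau\geq-L+1$. This changes $\cN$ negligibly, because of the weight $W_0$. Restricting to $\theta=\lambda S$, we obtain a profile $\vr'(x,t,\vt)$ and a phase $S'(x,t)$ for which, at frequency $\lambda'$,
\begin{equation}\label{out}
E_1(\vr',S')-(\cF(\rho)-\kappa\Delta\rho)\quad\text{and}\quad E_2(\vr',S')\quad\text{are negligible}.
\end{equation}
The derivatives of $\vr'$, $\nabla S'$ and $S'_t$ of order $i$ in $(x,t)$ and $l$ in $\vt$ are bounded by $\lambda^{o(1)}(\lambda\mu^2)^i\mu^l$. The profile depends on $\vt$ only for $x\in\cK':=\bigcup Q_1$.

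Let $G^1$ be the set of $x\in\bigcup Q_2$ with $|\lambda S(x,0)|\leq\omega(\frac\pi2-12\sqrt\eps)$ modulo $2\pi$. The squares cover $G$, and $\lambda S$ is equidistributed on each of them up to an error $O(\lambda^{-1/3})$. Hence $|G^1|\geq(1-C\sqrt\eps)|G|$. By \eqref{mixed} and \eqref{final}, for $x\in G^1$,
\begin{equation}\label{exact}
\vr'(x,0,\vt)=c'(x)+A'(x)\sin\frac{\vt-Y_*}{\omega'}\qquad\text{for }|\vt-Y_*|\leq\omega'(\tfrac\pi2-\eps'),
\end{equation}
with $(1-\sqrt\eps)A_*\leq A'(x)\leq1$. This identity is exact, so the error in (A3) is not passed on to the next stage.

\medskip
\emph{Step 3: the staircase.} The new layers have slope of size $\alpha$, which (A3) does not allow. We use Section~\ref{sec_three} again, now with $\Lambda=\lambda^{10}$ and $\tau=\Lambda t$. The class $\cS$ refers to these new scales. Consider the squares $P$ of the new grid that meet $G^1$. They lie in $\cK'$. In each one choose $x_P\in G^1$, and set
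\[
u^P=U\av{\vr'}(x_P,0),\qquad\Phi=x_1-u_1^Pt,\qquad\Gamma(\vt)=-\Big(\partial_\vt\vr'\int_0^\vt\widetilde{\vr'}\Big)\Big|_{(x_P,0)} .
\]
Integration by parts shows that $V^2:=\av\Gamma$ is the variance of $\vr'(x_P,0,\cdot)$. So $V\geq\frac1{10}$ by \eqref{exact}. Applying $\ell\partial_x$ or $\partial_\tau$ to $\vr'$ or $\nabla S'$ gains at least $\lambda^{-3}$. Also, $\nabla S'-e_2\in\alpha\cS$.

We look for a profile $\vr'+b(x,\tau,\theta,\vt)$ and a phase $S'+\Lambda^{-1}\Sigma(x,\tau,\theta)$. Let $\cX$ consist of the pairs $b,\Sigma\in W_0\cS$, with $b$ defined on $\T^2$ and $\Sigma$ on the old squares $Q$. We require that $\tilde b$ be supported in $\cK'$, and that $b$ and $\Sigma$ depend on $\theta$ only for $x\in\bigcup P_1$. Let $\cN_1$ and $\cN_2$ be the increments of $\Lambda^{-1}E_1$ and of $E_2$, relative to $(\vr',S')$.

We add a third equation to remove the slope. Let $\chi(x)\in\cS$ be supported in $\bigcup P_1$ and equal to $1$ on $\bigcup P_2$. Let $\psi(\theta)\in\cS$ have average $1$ and vanish for $|\theta|\leq\pi-\eps$. With a bar denoting the average in $\theta$, set
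\[
\cN_3=\big(\Sigma_\theta+\chi\,(\Xi-\psi\,\overline\Xi)\big)\big|_{\tau=0},\qquad\Xi=\partial_1S'+\Lambda^{-1}\partial_{x_1}\Sigma .
\]
Where $\chi=1$ and $\psi=0$, $\cN_3$ is the $x_1$-derivative of the new phase at $t=0$. The space $\cY$ consists of the triples $(F_1,F_2,F_3)$, where $(F_1,F_2)\in\cX$, and $F_3(x,\theta)\in\cS$ has zero average in $\theta$ and is supported in $\bigcup P_1$. We have $\cN(0)\in\alpha\cY$.

Now $\cD=e_1\partial_\theta+O(\lambda^{-5})$, and the new phase gradient is $\eta=\nabla S'+\cD\Sigma$. By \eqref{vlead}, the mean velocity changes by
\[
w=U\avv b-(\av b-\avv b)e_2+O(\lambda^{-5}).
\]
The oscillating velocity is $v=-(\widetilde{\vr'}+\tilde b)\Pi_\eta+O(\lambda^{-210})$, and the first component of $-\Pi_\eta$ is $\eta_1\eta_2/|\eta|^2$. Thus $v_1$ changes by $\widetilde{\vr'}\,\Sigma_\theta$, up to terms that are quadratic in $(b,\Sigma)$ or carry a factor $\alpha$.

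We insert this in \eqref{E12}. The transport of $b$ and $\Sigma$ by $U\av{\vr'}$ cancels against $\Phi_t\partial_\theta$, up to $O(\lambda^{-3})$. The terms containing $\cD\vr'$ are $O(\lambda^{-3})$. The term $v\cdot\cD b$ is quadratic or carries a factor $\alpha$, and $v\cdot\eta=O(\lambda^{-210})$. So $\cN-\cN(0)$ equals
\[
\cL(b,\Sigma)=\Big(b_\tau+\Gamma\Sigma_{\theta\theta},\ \ \Sigma_\tau+(U\avv b)_2-(\av b-\avv b),\ \ \Sigma_\theta|_{\tau=0}\Big),
\]
up to linear terms with coefficients $O(\alpha)$ and terms that are at least quadratic. This gives (i) and (ii) of Lemma~\ref{lem_iter}, with $Z_0=0$ and $\delta_0=\alpha$.

We solve $\cL(b,\Sigma)=(F_1,F_2,F_3)$ by Fourier series in $\theta$. The zero mode of $b$, and then that of $\Sigma$, are found by integrating from $\tau=-L$. For $n\neq0$, the functions $w_\pm=\av{b_n}\pm V|n|\Sigma_n$ have to satisfy
\[
\partial_\tau w_\pm=\pm V|n|w_\pm+\av{F_{1,n}}\pm V|n|F_{2,n},\qquad in\Sigma_n(0)=F_{3,n}.
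\]
Solve for $w_-$ forward from $w_-(-L)=0$. Solve for $w_+$ backward from $w_+(0)=w_-(0)+2V|n|\Sigma_n(0)$. Since $V|n|\geq\frac1{10}$ and $\eps$ is small, both solutions obey the bounds with weight $W_0$. Finally, put $\tilde b_n=\int_{-L}^\tau(\tilde F_{1,n}+n^2\tilde\Gamma\Sigma_n)$. The supports are preserved, and a bounded number of derivatives is lost. This proves (iii).

Lemma~\ref{lem_iter} gives $(b,\Sigma)\in\alpha\mu^{C}\cX$ with $\cN(b,\Sigma)$ negligible. Cut off both $b$ and $\Sigma$ near $\tau=-L$, and restrict to $\theta=\Lambda\Phi$. We obtain a pair $(\vr'',S'')$ that coincides with $(\vr',S')$ for $t\leq-L/\Lambda$ and still satisfies \eqref{out}.

\medskip
\emph{Step 4: conclusion.} Let $\rho'=\vr''(x,t,\lambda'S'')$ for $t\geq-L/(\alpha^2\lambda)$, and $\rho'=\rho$ at earlier times. This function is smooth. By \eqref{realize} and \eqref{out}, $\cF(\rho')-\cF(\rho)$ is negligible. The bound on $\rho'-\rho$ follows from the chain rule.

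It remains to check admissibility at frequency $\lambda'$. Here $(\lambda')^{1/20}=\lambda^{11}$ and $(\lambda')^{-\sigma}=\lambda^{-1/200}$. We shift $\vt$ by $Y_*$ and $S''$ by $-Y_*/\lambda'$. The phase is defined on the squares $Q$, which contain the $\lambda^{-11}$-neighborhood of $\cK'$.

We have $|\vr''|\leq\log\lambda+C$ and $\nabla S''=e_2+o(1)$. The derivatives of $\vr''$, $\nabla S''$ and $S''_t$ are bounded by $\lambda^{o(1)}(\lambda^{10}\mu^2)^i\mu^l$. For large $\lambda$ this gives (A1) up to the order $J(K+1)$. Condition (A2) holds because $E_2$ is negligible and $v\cdot\nabla S''=O(\lambda^{-210}\mu^C)$.

Let $G'$ be the set of $x\in\bigcup P_2$ with $|\Lambda x_1|\leq\pi-\eps$ modulo $2\pi$. Then $|G'|\geq(1-C\eps)|G^1|$. For $x\in G'$ the derivative $\partial_1S''(x,0)$ is negligible, since $\cN_3$ is. The profile $\vr''(x,0,\cdot)$ differs from $\vr'(x_P,0,\cdot)$ by at most $\alpha\mu^C\lambda^{o(1)}\leq\lambda^{-1/200}$. So (A3) follows from \eqref{exact}.
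\end{proof}

\section{Anomalous dissipation}\label{sec_diss}

For $\kappa>0$ we stop the cascade after finitely many stages. We then add one last generation of fingers, so thin that diffusion competes with their growth.

\begin{proposition}\label{prop_diff}
After increasing $\lambda_*(K)$, the following holds. Let $\rho$ be as in Proposition~\ref{prop_step}, with $|G|\geq1$, and let $\lambda^{-K}\leq\kappa\leq\lambda^{-3}$. Then there is $\rho^\kappa\in C^\infty(\T^2\times[-1,0])$, equal to $\rho$ for $t\leq-2\lambda^{-1/10}$, such that
\[
\|\cF(\rho^\kappa)-\cF(\rho)-\kappa\Delta(\rho^\kappa-\rho)\|_{C^K}\leq\lambda^{-1},\qquad\kappa\int_{-1}^0\|\nabla\rho^\kappa\|_{L^2}^2\,dt\geq c,
\]
where $c>0$ is an absolute constant.
\end{proposition}

\begin{proof}
Define $\lambda'$ by $\nu_0=\kappa(\lambda')^2/(\alpha^2\lambda)=\frac1{18}$. Then $\lambda^{3/2}\leq\lambda'\leq\lambda^K$, and $\nu=\nu_0/g\in[\frac1{36},\frac12]$ on each square. Carry out Step 1, and Step 2 up to \eqref{out}, using case (b) of Section~\ref{sec_finger}. Let $\rho^\kappa=\vr'(x,t,\lambda'S')$. The first estimate follows from \eqref{realize} and \eqref{out}.

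For $x\in Q_2$ and $\tau\in[-1/g,0]$ we have $b_\vt=-Am(s,g\tau)\sin\vt+o(1)$ and $|\eta|=1+o(1)$. The derivatives of $\vr'$ in $x$ are $o(\lambda')$. Since $\kappa(\lambda')^2dt=\nu_0\,d\tau$,
\[
\kappa\int_{-1}^0\|\nabla\rho^\kappa\|_{L^2}^2\,dt\geq\nu_0\sum_QA^2\int_{-1/g}^0\int_{Q_2}m^2(\lambda S/\omega,g\tau)\sin^2(\lambda'S')\,dx\,d\tau-o(1),
\]
where $\lambda S$ is taken in $[-\pi,\pi)$ modulo $2\pi$. On vertical segments $\partial_2S'=1+o(1)$ and $\partial_2S=q+o(1)$, and the scales satisfy $1/\lambda'\ll1/(\lambda\mu^C)$ and $1/\lambda\ll\ell$. We may therefore replace $\sin^2$ by $\frac12$, and then $m^2$ by its average in $\theta$, with an error $o(1)$. By Lemma~\ref{lem_finger}, the right side is at least $|G|/C-o(1)$.
\end{proof}

\begin{proof}[\textbf{\textup{Proof of Theorem~\ref{thm_diss}}}]
Let $\rho_n$, $f_n$ and $K_n$ be as in the proof of Theorem~\ref{thm_mix}, constructed with the increased $\lambda_*(K)$. For small $\kappa$, let $n=n(\kappa)$ be the least index with $\lambda_n^{-K_n}\leq\kappa$. Then $n\to\infty$ as $\kappa\to0$, and
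\begin{equation}\label{ksmall}
\kappa<\lambda_{n-1}^{-K_{n-1}}=\lambda_n^{-K_{n-1}/220}.
\end{equation}
In particular, $\kappa\leq\lambda_n^{-3}$ for small $\kappa$. Let $\rho^\kappa$ be given by Proposition~\ref{prop_diff} applied to $\rho_n$, and put $f^\kappa=\cF(\rho^\kappa)-\kappa\Delta\rho^\kappa$. Then $\rho^\kappa$ solves \eqref{ipm} with initial data $\rho_0$, and its dissipation is at least $c$.

For each fixed $i$ and all large $n$,
\[
\|f^\kappa-f\|_{C^i}\leq\lambda_n^{-1}+\|f_n-f\|_{C^i}+\kappa\|\Delta\rho_n\|_{C^i}.
\]
Summing the bounds on $\rho_{l+1}-\rho_l$ from Proposition~\ref{prop_step} gives $\|\rho_n\|_{C^{i+2}}=O(\lambda_n^{2i+5})$ as $n\to\infty$. Since $K_n\to\infty$, \eqref{ksmall} shows that the last term tends to zero. Hence $f^\kappa\to f$ in $C^\infty$, and translating time by $1$ completes the proof.
\end{proof}

\end{document}
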